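\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\dbZ{{\mathbb Z}}
\def\grm{{\mathfrak m}}\def\grM{{\mathfrak M}}\def\grN{{\mathfrak N}}
\def\grS{{\mathfrak S}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\Gt{\widetilde G}

\begin{document}
\title[The asymptotic formula in Waring's problem]{On the asymptotic formula in Waring's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gt(k)$ be the number of $k$th powers needed for the Hardy--Littlewood asymptotic formula to hold in Waring's problem. The known bounds for $\Gt(k)$ are quadratic in $k$. We show that the sharp $\ell^p$-improving inequality for $k$th powers, recently announced by Huang and Yu, gives $\Gt(k)\le k(4\log k+0.62)$. Independently of their work, we show that the critical exponents in the improving inequality and in Hua's lemma agree up to a factor $O(\log k)$.
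\end{abstract}
\maketitle

\section{Introduction}
Write $R_{s,k}(n)$ for the number of representations of $n$ as a sum of $s$ positive integral $k$th powers. Let $\Gt(k)$ be the least integer such that, for every $s\ge\Gt(k)$, one has
\begin{equation}\label{1.1}
R_{s,k}(n)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\grS_{s,k}(n)n^{s/k-1}+o(n^{s/k-1}),
\end{equation}
where $\grS_{s,k}(n)$ is the usual singular series. The mere existence of a representation has been known since Vinogradov to require only $O(k\log k)$ summands. For the formula \eqref{1.1}, even the main conjecture in Vinogradov's mean value theorem has so far delivered only about $k^2$. Our purpose is to show that a recent result in discrete harmonic analysis brings $\Gt(k)$ down to the order $k\log k$.

For $\phi:\dbZ\to\mathbb C$ and $P\ge1$, put
\[
A\phi(n)=P^{-1}\sum_{1\le x\le P}\phi(n-x^k).
\]
When $\lambda>1$, we say that $I(k,\lambda)$ holds if, uniformly in $P$ and $\phi$,
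\begin{equation}\label{1.2}
\|A\phi\|_{p'}\ll P^{\eps-k/(2\lambda-1)}\|\phi\|_p\qquad(p=2-1/\lambda).
\end{equation}
The norms are those of $\ell^p(\dbZ)$, and $1/p+1/p'=1$. Testing on a point mass shows that $\lambda\ge k$ is necessary. Thus $I(k,k)$ is the endpoint, on the line of duality, of the sharp range of $\ell^p$-improving estimates for $A$ (see \cite{HKLMY}). Huang and Yu \cite{HY} have announced a proof of the sharp improving bounds for every $k\ge4$. We use their result only in the form $I(k,k)$. It is a very recent preprint whose proof we have not checked, and we therefore display $I(k,k)$ as a hypothesis wherever it is needed.

\begin{theorem}\label{theorem1.1}
Let $k\ge4$, and grant the inequality $I(k,k)$. Then
\[
\Gt(k)\le k(4\log k+0.62).
\]
When $5\le k\le16$, one has in addition $\Gt(k)\le H(k)$, with $H(k)$ as in Table~$1$.
\end{theorem}

\begin{table}[h]
\begin{center}
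\begin{tabular}{ccccccccccccc}
\toprule
$k$&5&6&7&8&9&10&11&12&13&14&15&16\\
$H(k)$&22&31&41&51&63&75&88&101&114&129&143&158\\
\bottomrule
\end{tabular}\\[6pt]
\end{center}
\caption{Upper bounds for $\Gt(k)$}
\end{table}

For comparison, the work of Bourgain \cite{Bou} and Wooley \cite{Woo2012,Woo2019}, which rests on the main conjecture \cite{BDG,Woo2019}, gives
\[
\Gt(k)\le k^2-k+2\lfloor\sqrt{2k+2}\rfloor-1.
\]
This is $249$ when $k=16$. The same methods give $23$, $34$, $47$ and $61$ for $k=5,6,7,8$. The bounds for the classical function $G(k)$ in \cite{Woo2016,BW} have now been superseded by the linear bound of Chow and Dietmann \cite{CD} and its refinements (see \cite{Dav}). Those arguments confine the variables to integers with many small prime factors. They yield lower bounds for $R_{s,k}(n)$, but not \eqref{1.1}.

Theorem \ref{theorem1.1} follows from a mean value estimate for the classical Weyl sum
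\[
f(\alpha)=\sum_{1\le x\le P}e(\alpha x^k).
\]

\begin{theorem}\label{theorem1.2}
Let $k\ge4$, and grant $I(k,k)$. Then for every integer $t\ge2$ one has
\[
\int_0^1|f(\alpha)|^{2t}\d\alpha\ll P^{2t-k+\Delta_t+\eps},\qquad\text{where}\quad \Delta_t=(k-2)(1-1/k)^{t-2}.
\]
Moreover, whenever $s\ge k(4\log k+0.62)$, one has
\begin{equation}\label{1.3}
\int_0^1|f(\alpha)|^s\d\alpha\ll P^{s-k}.
\end{equation}
\end{theorem}

Exponents that decay geometrically in this way are familiar for diminishing ranges and for smooth numbers. Here the variables are unrestricted. Our last theorem makes no use of \cite{HY}.

\begin{theorem}\label{theorem1.3}
Let $k\ge3$. If $I(k,\lambda)$ holds, then \eqref{1.1} and \eqref{1.3} hold for every integer $s\ge4\lambda\log k+k+3$. Conversely, if \eqref{1.3} holds for some real $s>1$, even with a loss of $P^\eps$, then $I(k,(s+1)/2)$ holds.
\end{theorem}

In particular, any inequality $I(k,\lambda)$ with $\lambda=o(k^2/\log k)$ would already give $\Gt(k)=o(k^2)$.

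The deduction is short, and the arithmetic depth lies in \cite{HY} and \cite{BDG}. We regard the normalised representation function of a sum of $t$ powers as the $t$-step distribution of a random walk on $\dbZ$. The improving inequality then plays the part of Nash's inequality \cite{Nash} for this walk, much as hypercontractivity does in the study of mixing times \cite{DSC}. This argument occupies \S3, where we combine it with the minor arc mean value of \cite{Woo2012,Woo2016}. The major arcs are treated in \S4.

The connection between such operators and mean values of Weyl sums goes back to Stein and Wainger \cite{SW}. The converse in Theorem \ref{theorem1.3} is in essence known (see \cite{SW,Pie,HKLMY}). Carro \cite{Car} has also studied the relation with Hypothesis $K^*$. We obtain no bound linear in $k$, and we explain at the end of \S3 why the logarithm is intrinsic to the method.

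Any statement containing $\eps$ is asserted for every $\eps>0$. Implicit constants may depend on $k$, $s$, $t$, $\lambda$ and $\eps$. We write $e(z)=e^{2\pi iz}$ and $K=k(k+1)$.

\section{Preliminaries}
Fix $k\ge3$. When counting representations of a large integer $n$ we take $P=n^{1/k}$, so that orthogonality gives
\begin{equation}\label{2.1}
R_{s,k}(n)=\int_0^1f(\alpha)^se(-n\alpha)\d\alpha.
\end{equation}
We use the dissection of \cite{Woo2016}. The major arcs $\grM$ are the union of the sets
\[
\{\alpha\in[0,1):|q\alpha-a|\le(2k)^{-1}P^{1-k}\}
\]
over $0\le a\le q\le P$ with $(a,q)=1$. The minor arcs are $\grm=[0,1)\setminus\grM$.

For an integer $t\ge0$, we call $\Delta>0$ \emph{admissible for $t$} if
\[
\int_0^1|f(\alpha)|^{2t}\d\alpha\ll P^{2t-k+\Delta+\eps}.
\]
Any number larger than an admissible one is admissible. Trivially $k$ is admissible for $0$. By Hua's lemma \cite[Lemma 2.5]{Vau1997}, the number $k-2$ is admissible for $2$.

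Improving inequalities are often stated without $\eps$ in an open range, namely as
\[
\|A\phi\|_{r'}\ll P^{-k(1/r-1/r')}\|\phi\|_r\qquad(2-1/k<r\le2).
\]
This form implies $I(k,k)$. Indeed, with $p=2-1/k$ one has $\|A\phi\|_{p'}\le\|A\phi\|_{r'}$ and $\|\phi\|_r\le\|\phi\|_p$, and we may take $r$ as close to $p$ as we please. The behaviour at the endpoint is therefore immaterial to us.

\section{The minor arc contribution}
We first put the improving inequality into the form of a Nash inequality.

\begin{lemma}\label{lemma3.1}
Suppose that $I(k,\lambda)$ holds. Then for every finitely supported $\phi$,
\[
\|A\phi\|_2^2\ll P^{\eps-k/\lambda}\|\phi\|_1^{2/\lambda}\|\phi\|_2^{2-2/\lambda}.
\]
\end{lemma}

\begin{proof}
The operator $A$ has norm at most $1$ on $\ell^1(\dbZ)$. We interpolate between this bound and \eqref{1.2} by the Riesz--Thorin theorem, giving the latter the weight $\theta=(2\lambda-1)/(2\lambda)$. Since $1/p=\lambda/(2\lambda-1)$ and $1/p'=(\lambda-1)/(2\lambda-1)$, we have
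\[
1-\theta+\frac{\theta}{p}=\frac{\lambda+1}{2\lambda},\qquad
1-\theta+\frac{\theta}{p'}=\frac12,\qquad
\frac{k\theta}{2\lambda-1}=\frac{k}{2\lambda}.
\]
Hence
\[
\|A\phi\|_2\ll P^{\eps-k/(2\lambda)}\|\phi\|_{2\lambda/(\lambda+1)}.
\]
As $(\lambda+1)/(2\lambda)=1/\lambda+\tfrac12(1-1/\lambda)$, H\"older's inequality bounds the last norm by $\|\phi\|_1^{1/\lambda}\|\phi\|_2^{1-1/\lambda}$. The lemma follows on squaring.
\end{proof}

\begin{lemma}\label{lemma3.2}
Suppose that $I(k,\lambda)$ holds and that $\Delta$ is admissible for $t$. Then $(1-1/\lambda)\Delta$ is admissible for $t+1$.
\end{lemma}

\begin{proof}
Let $P^t\phi_t(m)$ be the number of solutions of $m=x_1^k+\dots+x_t^k$ with $1\le x_i\le P$. Thus $\phi_0$ is the unit mass at $0$. We have $\phi_{t+1}=A\phi_t$ and $\|\phi_t\|_1\le1$. By orthogonality,
\[
\|\phi_t\|_2^2=P^{-2t}\int_0^1|f(\alpha)|^{2t}\d\alpha\ll P^{\Delta-k+\eps}.
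\]
Lemma \ref{lemma3.1} therefore gives
\[
\|\phi_{t+1}\|_2^2\ll P^{\eps-k/\lambda}\bigl(P^{\Delta-k}\bigr)^{1-1/\lambda}=P^{(1-1/\lambda)\Delta-k+\eps}.
\]
A second appeal to orthogonality completes the proof.
\end{proof}

Starting from $t=2$ with $\lambda=k$, we obtain the first assertion of Theorem \ref{theorem1.2} by induction. The iteration alone never makes the exponent negative. For that we use the estimate on which \cite{Woo2016} is based.

\begin{lemma}\label{lemma3.3}
One has $\int_\grm|f(\alpha)|^K\d\alpha\ll P^{K-k-1+\eps}$.
\end{lemma}

\begin{proof}
This is \cite[Lemma 3.1]{Woo2016}, whose proof applies to all $k\ge3$. Let $J$ be the number of solutions of Vinogradov's system of degree $k$ in $K$ variables lying in $[1,P]$. By \cite[Theorem 2.1]{Woo2012} the integral is $O(P^{k(k-1)/2-1+\eps}J)$. By \cite[Theorem 1.1]{BDG} we have $J\ll P^{K/2+\eps}$.
\end{proof}

\begin{lemma}\label{lemma3.4}
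Let $\Delta$ be admissible for $t$, and put
\[
\sigma=\frac{2t+K\Delta}{1+\Delta}.
\]
Then for each real $s>\sigma$ there is a $\delta>0$ with $\int_\grm|f(\alpha)|^s\d\alpha\ll P^{s-k-\delta}$.
\end{lemma}

\begin{proof}
If $s\ge K$, use Lemma \ref{lemma3.3} and the trivial bound $|f(\alpha)|\le P$. Suppose then that $\sigma<s<K$. Since $\sigma$ lies between $2t$ and $K$, we have $2t<s<K$. Write $s=(1-\omega)2t+\omega K$, so that $\Delta/(1+\Delta)<\omega<1$. By H\"older's inequality and Lemma \ref{lemma3.3},
\begin{align*}
\int_\grm|f(\alpha)|^s\d\alpha
&\le\Bigl(\int_0^1|f(\alpha)|^{2t}\d\alpha\Bigr)^{1-\omega}\Bigl(\int_\grm|f(\alpha)|^K\d\alpha\Bigr)^{\omega}\\
&\ll P^{s-k+(1-\omega)\Delta-\omega+\eps}.
\end{align*}
The condition on $\omega$ ensures that $(1-\omega)\Delta-\omega<0$.
\end{proof}

\begin{table}[h]
\begin{center}
\begin{tabular}{cccc@{\qquad\qquad}cccc}
\toprule
$k$&$t$&$\Delta$&$\sigma<$&$k$&$t$&$\Delta$&$\sigma<$\\
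\midrule
5&6&1.2288&21.93&11&33&0.4689&87.07\\
6&10&0.9303&30.61&12&39&0.3998&100.28\\
7&14&0.7864&40.33&13&44&0.3815&113.96\\
8&18&0.7085&50.93&14&51&0.3178&128.05\\
9&23&0.5901&62.33&15&57&0.2924&142.51\\
10&28&0.5169&74.41&16&63&0.2732&157.33\\
\bottomrule
\end{tabular}\\[6pt]
\end{center}
\caption{Parameters for $5\le k\le16$}
\end{table}

It remains to choose the parameters.

\begin{lemma}\label{lemma3.5}
In each of the following cases there is a $\delta>0$ for which
\begin{equation}\label{3.1}
\int_\grm|f(\alpha)|^s\d\alpha\ll P^{s-k-\delta}.
\end{equation}
\begin{enumerate}
\item[(a)] $k\ge4$, the inequality $I(k,k)$ holds, and $s\ge k(4\log k+0.62)-1$.
\item[(b)] $5\le k\le16$, the inequality $I(k,k)$ holds, and $s\ge H(k)$.
\item[(c)] $I(k,\lambda)$ holds, and $s\ge4\lambda\log k+k+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $I(k,\lambda)$ holds, then Lemma \ref{lemma3.2}, iterated from $t=0$, shows that $k(1-1/\lambda)^t$ is admissible for $t$. Hence so is $ke^{-t/\lambda}$.

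In case (a), take $t=\lceil k\log(k^2/2)\rceil$, so that $\Delta=2/k$ is admissible. Since $2-2\log2<0.614$, we have
\[
2t+K\Delta<B,\qquad\text{where}\quad B=4k\log k+0.614k+4.
\]
Also $2B\ge5(k+2)$. It follows that
\[
\sigma<\frac{kB}{k+2}=B-\frac{2B}{k+2}\le B-5<s,
\]
and Lemma \ref{lemma3.4} applies.

In case (b), take $t$ and $\Delta$ from Table~2. The entry $\Delta$ is $\Delta_t$ rounded upwards, so it is admissible. In every row $\sigma<H(k)$.

In case (c), take $t=\lceil2\lambda\log k\rceil$ and $\Delta=1/k$. Then $\sigma<2t+k+1<s$.
\end{proof}

The following example shows that the improving inequality alone cannot give faster than geometric decay. On $(\dbZ/2\dbZ)^r$, let $\nu$ be the probability measure with Fourier coefficients $\widehat\nu(\xi)=\rho^{|\xi|}$, where $\rho=1-1/\lambda$ and $|\xi|$ is the Hamming weight. By Bonami's hypercontractive inequality \cite{Bon}, convolution with $\nu$ satisfies the analogue of \eqref{1.2}, with $2^r$ in place of $P^k$. On the other hand,
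\[
\sum_\xi|\widehat\nu(\xi)|^s=(1+\rho^s)^r.
\]
The analogue of $\Delta$ at the $s$th moment is therefore $k\log_2(1+\rho^s)$. This falls below $1$ only when $s\gg\lambda\log k$. A linear bound for $\Gt(k)$ would thus need further arithmetic information.

\section{The major arc contribution and the proofs of the theorems}
Suppose that $s$ satisfies one of the conditions of Lemma \ref{lemma3.5}. In every case $s\ge2k+1$, since $\lambda\ge k$. We prune the major arcs as in \cite[\S4]{Woo2016}. Put $W=\log\log P$, and let $\grN$ be the union of the sets
\[
\grN(q,a)=\{\alpha\in[0,1):|\alpha-a/q|\le WP^{-k}\}
\]
over $0\le a\le q\le W$ with $(a,q)=1$. For large $P$ these sets are disjoint and contained in $\grM$. Since $s\ge k+2$, we find from \cite[Lemma 5.1]{Vau1989} and the trivial bound for $f$ that
\begin{equation}\label{4.1}
\int_\grM|f(\alpha)|^s\d\alpha\ll P^{s-k},\qquad
\int_{\grM\setminus\grN}|f(\alpha)|^s\d\alpha\ll P^{s-k}W^{\eps-1/k}.
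\end{equation}
The first of these bounds and \eqref{3.1} give \eqref{1.3}. This completes the proof of Theorem \ref{theorem1.2}.

Now let $s$ be an integer, and define
\[
S(q,a)=\sum_{r=1}^qe(ar^k/q),\qquad v(\beta)=\int_0^Pe(\beta\gamma^k)\d\gamma.
\]
On $\grN(q,a)$, we have by \cite[Theorem 4.1]{Vau1997} that
\[
f(\alpha)=q^{-1}S(q,a)v(\alpha-a/q)+O(W^2).
\]
The measure of $\grN$ is $O(W^3P^{-k})$. Combining these facts with \eqref{2.1}, \eqref{3.1} and \eqref{4.1}, we obtain
\[
R_{s,k}(n)=\sum_{q\le W}\sum_{\substack{a=1\\(a,q)=1}}^q\Bigl(\frac{S(q,a)}q\Bigr)^se(-na/q)
\int_{-WP^{-k}}^{WP^{-k}}v(\beta)^se(-n\beta)\d\beta+o(P^{s-k}).
\]

We next use the standard bounds
\[
S(q,a)\ll q^{1-1/k},\qquad v(\beta)\ll P(1+P^k|\beta|)^{-1/k}
\]
(see \cite[Theorems 4.2 and 7.3]{Vau1997}). Since $s\ge2k+1$, the double sum is $\grS_{s,k}(n)+O(W^{-1/k})$, and $\grS_{s,k}(n)\ll1$. The integral may be extended to the whole line with an error $O(P^{s-k}W^{-1})$. The completed integral is the classical singular integral, whose value is
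\[
\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}n^{s/k-1}.
\]
This proves \eqref{1.1} in each of the three cases of Lemma \ref{lemma3.5}. Cases (a) and (b) give Theorem \ref{theorem1.1}. Case (c) gives the first assertion of Theorem \ref{theorem1.3}.

For the converse in Theorem \ref{theorem1.3}, put $\lambda=(s+1)/2$ and $p=2-1/\lambda$, so that $1/p=1/s+1/p'$. Write $\widehat\phi(\alpha)=\sum_m\phi(m)e(\alpha m)$. Then $\widehat{A\phi}=P^{-1}f\widehat\phi$. By H\"older's inequality and two applications of the Hausdorff--Young inequality,
\[
\|A\phi\|_{p'}\le P^{-1}\|f\widehat\phi\|_{L^p}\le P^{-1}\|f\|_{L^s}\|\widehat\phi\|_{L^{p'}}\ll P^{\eps-k/s}\|\phi\|_p.
\]
As $s=2\lambda-1$, this is $I(k,\lambda)$, and the proof of Theorem \ref{theorem1.3} is complete.

\end{document}
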